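\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Alt}{\operatorname{Alt}}

\title[Products of manifolds]{Products of manifolds: Gromov's inequalities for the simplicial volume are optimal up to polynomial factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57N65; Secondary 20F67, 55N10}
\keywords{Simplicial volume, cup product, ramified covering, systolic complex}

\begin{document}
\begin{abstract}
Gromov showed that the ratio between the simplicial volume of a product of two manifolds and the product of their simplicial volumes lies between $1$ and a binomial coefficient. We prove that both bounds are optimal up to a factor polynomial in the dimension, and that for the lower bound such a factor is necessary. In particular, the ratio is not a function of the dimensions of the factors.
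\end{abstract}
\maketitle

\section{Introduction}
The simplicial volume is multiplicative under finite coverings and, from dimension three on, additive under connected sums. Its behaviour under products is much less understood. Is $\|M\times N\|$ equal to $\|M\|\,\|N\|$ times a dimensional constant? If not, how small and how large can it be?

For closed connected oriented manifolds $M,N$ of dimensions $m,n$ and of non-zero simplicial volume, set
$$\varrho(M,N)=\frac{\|M\times N\|}{\|M\|\,\|N\|}.$$
The general estimates go back to Gromov \cite{gromov} (see also \cite[Chapter F]{BP}):
\begin{equation}\label{gromov}
1\leq \varrho(M,N)\leq\binom{m+n}{m}.
\end{equation}
Bucher proved that $\varrho=3/2$ for two surfaces \cite{bucher1} and raised the lower bound when one factor is a surface \cite{bucher2}. Heuer and L\"oh showed that the constant $3/2$ governs the product of any two homology classes of degree two \cite{HL}. When both dimensions are large, we know of no improvement of \eqref{gromov}, nor of two pairs with the same dimensions and different ratios.

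We first show that the binomial coefficient cannot be substantially lowered.

\begin{theorem}\label{thm:large}
For all $m,n\geq4$ there are closed connected oriented smooth manifolds $M,N$ of dimensions $m,n$ and of non-zero simplicial volume such that
$$\varrho(M,N)\geq (m+n)^{-20}\binom{m+n}{m}.$$
\end{theorem}

The lower bound, on the other hand, is never attained.

\begin{proposition}\label{prop:cup}
For all $M,N$ as in \eqref{gromov},
$$\varrho(M,N)\geq\sqrt{\frac{(m+1)(n+1)}{m+n+1}}.$$
\end{proposition}

For $m=n$ this grows like $\sqrt{m/2}$. No improvement beyond polynomial growth is possible:

\begin{theorem}\label{thm:small}
For all $m,n\geq4$ there are closed connected oriented smooth manifolds $M,N$ of dimensions $m,n$ and of non-zero simplicial volume such that
$$\varrho(M,N)\leq (m+n)^{26}.$$
\end{theorem}

Thus, for two factors of dimension $m$, the supremum of $\varrho$ is $4^m m^{-O(1)}$ and its infimum is $m^{\Theta(1)}$. There is no formula $\|M\times N\|=c(m,n)\|M\|\,\|N\|$ as soon as $\binom{m+n}{m}>(m+n)^{46}$, for instance when $m=n\geq210$. We have not tried to optimise the exponents. The exact constants remain unknown, and the two theorems give no information in small dimensions.

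Our starting point is the method of Bucher and Campagnolo \cite{BC}, which builds on \cite{bucher1,bucher2}. They alternate a cup or cap product with the Euler class of a surface bundle, estimate it on one simplex, and deduce an inequality for the simplicial volume; their strict inequalities come from ramified coverings. We apply the one-simplex estimate to arbitrary cocycles, which gives Proposition \ref{prop:cup}. We then prove a converse: on suitable ramified coverings, computations made in one simplex, or in one product of simplices, determine the $\ell^1$-norms up to a polynomial factor. The coverings come from a theorem of Otto \cite{otto} and are locally systolic in the sense of Januszkiewicz and \'Swi\k{a}tkowski \cite{JS}, who first constructed coverings of this kind. The main new ingredient is a straightening whose norm is polynomial in the dimension.

Section \ref{sec:def} collects definitions and known results. In Section \ref{sec:cover} we construct the coverings and the straightening. The three statements above are proved in Sections \ref{sec:large}, \ref{sec:cup} and \ref{sec:small}.

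\section{Definitions and tools}\label{sec:def}
Coefficients are real unless specified otherwise. Throughout, $p=m+n$.

\subsection{Simplicial volume}
The $\ell^1$-norm $\|\alpha\|_1$ of a homology class is the infimum of $\sum|\lambda_i|$ over the singular cycles $\sum\lambda_i\Delta_i$ representing it, and $\|M\|=\|[M]\|_1$. The norm $\|\beta\|$ of a cohomology class is the infimum of the sup norms of its representatives. Both are semi-norms. We have $|\langle\beta,\alpha\rangle|\leq\|\beta\|\,\|\alpha\|_1$, and if $\langle\beta,[M]\rangle=1$ then $\|M\|=1/\|\beta\|$ \cite[Proposition F.2.2]{BP}.

The following standard argument (compare \cite{CL,HL}) allows us to work with homology classes.

\begin{proposition}\label{prop:realise}
Let $Y,Y'$ be finite connected complexes and $m,n\geq4$. Let $\alpha\in H_m(Y,\Q)$ and $\alpha'\in H_n(Y',\Q)$ have non-zero norm. Then there are closed connected oriented smooth manifolds $M,N$ of dimensions $m,n$ with
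$$\varrho(M,N)=\frac{\|\alpha\times\alpha'\|_1}{\|\alpha\|_1\|\alpha'\|_1}.$$
\end{proposition}
\begin{proof}
By Thom's theorem \cite{thom}, a non-zero multiple of $\alpha$ is represented by a map $M\to Y$ from a closed oriented smooth manifold. As $m\geq4$ and $\pi_1(Y)$ is finitely presented, surgeries on $0$- and $1$-spheres make $M$ connected and this map an isomorphism on fundamental groups. Choose $N\to Y'$ in the same way. By Gromov's mapping theorem \cite[Section 3.1]{gromov}, a map inducing an isomorphism on fundamental groups preserves the $\ell^1$-norm on homology. Apply this to the two maps and to their product.
\end{proof}

\subsection{Affine chains}
Consider a simplicial complex, or a product of two such, with its natural cell structure. For points $a_0,\dots,a_j$ of a common closed cell, let $[a_0,\dots,a_j]$ be the affine singular simplex they span. By acyclic carriers, these \emph{affine chains} compute the singular homology.

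We identify a simplex $\sigma$ with its set of vertices, and its points with the probability measures on this set. For a tuple $a=(a_i)$ of points of $\sigma$, put
$$\theta(a)=\min_b\sum_i\|a_i-b_i\|_1,$$
where $b$ runs over the tuples of points of $\sigma$ with at most two distinct entries. Changing one entry at a time gives the following estimate. If $\Phi$ is affine in each variable, is bounded by $C$, and vanishes on all such tuples $b$, then
\begin{equation}\label{lipschitz}
|\Phi(a)|\leq C\,\theta(a).
\end{equation}

\subsection{Large complexes}
A simplicial complex is \emph{$k$-large} if it is flag and has no induced cycle of length $\ell$ with $4\leq\ell<k$. It is \emph{chordal} if it is $k$-large for every $k$. Both properties pass to full subcomplexes, in particular to links. We write $d$ for the distance in the $1$-skeleton. Given a simplex $\sigma$, the \emph{level} of a vertex $x$ is $d(x,\sigma)$, and the \emph{parents} of $x$ are its neighbours of level $d(x,\sigma)-1$.

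\begin{theorem}[\cite{JS}, Sections 1, 4 and 7]\label{JS}
Let $k\geq6$ and let $Z$ be the universal cover of a finite connected $k$-large complex. Then $Z$ is $k$-large and contractible. If $\sigma,\tau$ are simplices of $Z$ and all vertices of $\tau$ have the same level $r\geq1$ with respect to $\sigma$, then their common parents span a non-empty simplex.
\end{theorem}

In a $k$-large complex, closed edge paths of length less than $k$ can be contracted along chords. Hence, for $k\geq6$, a finite connected $k$-large complex of diameter less than $(k-1)/2$ is simply connected, and so contractible. In particular, finite connected chordal complexes are contractible.

A finite connected chordal complex has a \emph{clique tree} \cite{gavril}. This is a tree whose nodes are the maximal simplices, such that the nodes containing any given vertex form a subtree. We identify an edge $\beta\beta'$ of the tree with the non-empty simplex $\beta\cap\beta'$. Every edge path joining vertices that appear on opposite sides of this edge meets $\beta\cap\beta'$.

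\section{Ramified coverings}\label{sec:cover}

\subsection{Construction of the coverings}\label{sec:construction}
Let $G$ be a group generated by a set $E$ of involutions. A \emph{coset cycle} of length $\ell\geq2$ is a family $(g_i,E_i)_{i\in\Z/\ell}$, with $g_i\in G$ and $E_i\subset E$, such that for all $i$
$$g_{i+1}\in g_i\langle E_i\rangle\quad\text{and}\quad g_i\langle E_{i-1}\cap E_i\rangle\cap g_{i+1}\langle E_i\cap E_{i+1}\rangle=\emptyset.$$
The absence of coset cycles of length $2$ means that $\langle E_1\rangle\cap\langle E_2\rangle=\langle E_1\cap E_2\rangle$ for all $E_1,E_2\subset E$.

\begin{theorem}[Otto \cite{otto}]\label{otto}
Let $G_0$ be a finite group generated by a set $E$ of involutions, and let $k\geq2$. There is a finite group $G$, generated by a copy of $E$ consisting of involutions, such that the identity of $E$ extends to a homomorphism $G\to G_0$ and $G$ has no coset cycle of length at most $k$.
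\end{theorem}

Fix integers $m\geq2$ and $Q\geq1$. Let $\Omega_j$ be the finite set of alternating $m$-cocycles on the simplex $\{0,\dots,j\}$ with values in $\Z\cap[-Q,Q]$. Under pull-back these sets form a simplicial set, whose chain complex we denote by $K$. For $j<m$ the set $\Omega_j$ is a point. The set $\Omega_m$ consists of one element $(u)$ for each integer $|u|\leq Q$. An element of $\Omega_{m+1}$ is a sequence of $m+2$ such integers with vanishing alternating sum, and the sequences $(u,u+1,1,0,\dots,0)$ give the relations $(u+1)=(u)+(1)$ in normalised homology. Therefore
\begin{equation}\label{homology}
H_0(K)=\R,\qquad H_j(K)=0\ \text{ for }0<j<m,\qquad H_m(K)=\R\,\eta,
\end{equation}
where $\eta$ is the class of $(1)-(0)$. The tautological cocycle $(u)\mapsto u$ takes the value $1$ on $\eta$.

\begin{proposition}\label{prop:cover}
Let $D\geq m$ and $k\geq6$. There exist a finite connected $k$-large complex $Y$ of dimension $D$, a simplicial $m$-cocycle $a$ on $Y$ with $\|a\|_\infty\leq Q$, and for every $\omega\in\Omega_j$, $j\leq D$, a probability measure $t(\omega)$ with rational weights on the ordered $j$-simplices of $Y$, such that:
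\begin{enumerate}
\item $a$ restricts to $\omega$ on every simplex in the support of $t(\omega)$;
\item the $i$-th face map sends $t(\omega)$ to $t(\partial_i\omega)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $I=\{0,\dots,D\}$. Let $E$ be the set of pairs $e=(\{\omega,\omega'\},J_e)$, where $\omega\neq\omega'$ are in $\Omega_D$, $\emptyset\neq J_e\subset I$ and $\omega|_{J_e}=\omega'|_{J_e}$. Let $e$ act on $\Omega_D$ as the transposition of $\omega$ and $\omega'$. Apply Theorem \ref{otto} to the group generated by $E$ in $\operatorname{Sym}(\Omega_D)\times(\Z/2)^E$. The resulting group $G$ acts on $\Omega_D$ on the right.

For $\emptyset\neq J\subset I$ put $G_J=\langle e\mid J\subset J_e\rangle$. Then $G_J\cap G_{J'}=G_{J\cup J'}$, and the orbits of $G_J$ are exactly the fibres of $\omega\mapsto\omega|_J$.

The vertices of \emph{colour} $i\in I$ of $Y$ are the cosets $gG_{\{i\}}$. A set of vertices spans a simplex if the cosets have a common element. Thus the simplices with set of colours $J$ correspond to the cosets $gG_J$, and $\dim Y=D$. Since the groups $G_{\{i\}}$ generate $G$, the complex is connected.

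Three cosets of subgroups $G_J$ that meet pairwise but have no common element would give a coset cycle of length $3$: take one $g_i$ in each pairwise intersection. Non-empty intersections of such cosets are again such cosets, so by induction any pairwise intersecting family has a common element. Hence $Y$ is flag. In the same way, an induced cycle of length $\ell\geq4$ gives a coset cycle of length $\ell$. So $Y$ is $k$-large.

Fix $\omega^*\in\Omega_D$ and let $a$ be equal to $(\omega^*g)|_J$ on the simplex $gG_J$. This is well defined and compatible with faces. Every admissible cocycle on $J$ occurs, since it extends to $I$ by pull-back under a retraction $I\to J$.

The stabiliser $H$ of $\omega^*$ acts on $Y$ on the left and preserves the colours and $a$. It is transitive on the simplices with given colours and given restriction of $a$. Indeed, if $(\omega^*g)|_J=(\omega^*g')|_J$, then $\omega^*g'=\omega^*gf$ for some $f\in G_J$, and $g'f^{-1}g^{-1}\in H$ sends $gG_J$ to $g'G_J$.

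To define $t(\omega)$, choose uniformly an injective colouring $\{0,\dots,j\}\to I$, and then choose uniformly an ordered simplex with these colours on which $a$ restricts to $\omega$. The colouring of the $i$-th face is again uniform. Given this colouring, the law of the face is $H$-invariant, hence uniform. This proves (2).
\end{proof}

We regard $t$ as a chain map from $K_{\leq D}$ to the chains of $Y$. It is essentially the transfer of the ramified covering $Y\to H\backslash Y$. The class $\alpha=t_*\eta\in H_m(Y,\Q)$ satisfies
\begin{equation}\label{alpha}
\langle a,\alpha\rangle=1.
\end{equation}

\subsection{Straightening in such coverings}\label{sec:straight}
Fix an integer $s\geq3$ and set
$$k=200s^5,\qquad B=22s^8.$$
Let $Y$ be a finite connected $k$-large complex of dimension less than $s$, let $Z$ be its universal cover, and let $V$ be the vertex set of $Z$.

Let $\sigma$ be a simplex of $Z$ and $x\in V$. Starting from $x$, move repeatedly to a uniformly chosen parent until $\sigma$ is reached, and let $\pi_\sigma x\in\sigma$ be the law of the endpoint. This averaging is in the spirit of Mineyev's flow on hyperbolic groups \cite{mineyev}. Let $P_\sigma(x)$ be the set of vertices of $\sigma$ nearest to $x$. By induction on $d(x,\tau)$,
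\begin{equation}\label{compatible}
P_\tau(x)\subset\sigma\subset\tau\quad\Longrightarrow\quad\pi_\tau x=\pi_\sigma x,
\end{equation}
because $x$ then has the same parents with respect to $\sigma$ and $\tau$, and they satisfy the same hypothesis.

For a finite non-empty set $S\subset V$ and simplices $\sigma,\tau$, define
$$A_S(\tau)=\bigcup_{x\in S}P_\tau(x),\qquad \mu(\tau)=\sum_{\tau'\supset\tau}(-1)^{|\tau'|-|\tau|},\qquad c_S(\sigma)=\sum_{\tau:\,A_S(\tau)=\sigma}\mu(\tau).$$
These sums are finite, as $Z$ is locally finite. For $\mathbf x=(x_0,\dots,x_j)$ with $j<s$ and $S=\{x_0,\dots,x_j\}$, put
\begin{equation}\label{str}
\str(\mathbf x)=\sum_\sigma c_S(\sigma)\,[\pi_\sigma x_0,\dots,\pi_\sigma x_j].
\end{equation}

\begin{proposition}\label{prop:straight}
The sum \eqref{str} is finite and does not change if $S$ is replaced by a larger set with at most $s$ elements. Moreover $\str(x)=[x]$ for $x\in V$, and
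$$\sum_\sigma|c_S(\sigma)|\,\theta(\pi_\sigma x_0,\dots,\pi_\sigma x_j)\leq B.$$
\end{proposition}

We need four claims. In the first one, levels are taken with respect to an arbitrary fixed simplex, and a set of vertices has \emph{width} at most $w$ if it has at most $w$ elements in each level.

\begin{claim}\label{cl:width}
Let $U\subset V$ have width at most $w$, where $2w+2<k$.
\begin{enumerate}
\item If two vertices $x,y$ of level $r$ are joined by a path whose interior vertices lie in $U$ and have level greater than $r$, then $d(x,y)\leq1$.
\item The full subcomplex on $U$ is chordal.
\end{enumerate}
Furthermore, every geodesic has width at most $8$.
\end{claim}
\begin{proof}
(1) We may assume $r\geq1$. By induction on the height of the path above $r$, each excursion above level $r+1$ has equal or adjacent ends and can be cut out. So we may assume that the interior of the path lies in level $r+1$. Take a shortest such path; its length is at most $w+1$.

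Suppose $d(x,y)\geq2$. By Theorem \ref{JS}, two parents of a vertex are equal or adjacent, and two adjacent vertices in the same level have a common parent. Taking common parents of consecutive vertices yields a path from $x$ to $y$ in level $r$. Doing so once more yields a path of length at most $w+1$ with interior in level $r-1$. A shortest such path and the upper one form an induced cycle of length between $4$ and $2w+2$, which is impossible.

(2) Consider an induced cycle of length at least $4$ in $U$. If it meets at most two levels, its length is at most $2w<k$, which is impossible. Otherwise choose a level $r$ strictly between its lowest and highest ones, and a maximal arc above level $r$. The two neighbours of this arc are distinct and not consecutive on the cycle. By (1) they span a chord, a contradiction.

Finally, consider a maximal run of consecutive vertices of a geodesic in one level. It has at most $4$ vertices: otherwise (1), applied to five consecutive vertices and to parents of the first and last, puts these two at distance at most $3$. By (1) again, the run cannot have two neighbours on the geodesic that are both lower. So along the geodesic the level first decreases weakly and then increases weakly, and each level contains at most two runs.
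\end{proof}

Put $(x|y)_\sigma=\frac12\bigl(d(x,\sigma)+d(y,\sigma)-d(x,y)\bigr)\geq-\frac12$ and $q=1-1/s$.

\begin{claim}\label{cl:decay}
We have $\|\pi_\sigma x-\pi_\sigma y\|_1\leq2q^{(x|y)_\sigma-1}$.
\end{claim}
\begin{proof}
Assume $(x|y)_\sigma>1$ and let $r_0=\lceil(x|y)_\sigma\rceil-1$. By the triangle inequality, a geodesic from $x$ to $y$ stays above level $r_0$. Let $x_r,y_r$ be the positions in level $r\leq r_0$ of any two descents from $x$ and $y$. The two descents and the geodesic together have width at most $10$, so $d(x_r,y_r)\leq1$ by Claim \ref{cl:width}.

For $r\geq1$, the vertices $x_r,y_r$ therefore have a common parent, and each has at most $s$ parents. We can couple the random descents so that at each of the last $r_0$ steps they meet with conditional probability at least $1/s$, and stay together afterwards. Their endpoints then differ with probability at most $q^{r_0}$.
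\end{proof}

Clearly $c_S(\sigma)=0$ unless $A_S(\sigma)=\sigma$. Suppose $A_S(\sigma)=\sigma$. Let $L_S(\sigma)$ be the full subcomplex of the link of $\sigma$ on the vertices $v$ such that $d(x,v)\leq d(x,\sigma)$ for some $x\in S$. A simplex $\tau\supset\sigma$ satisfies $A_S(\tau)=\sigma$ exactly when it has no vertex in $L_S(\sigma)$. Exchanging the two sums in the definition of $c_S$ gives
\begin{equation}\label{euler}
c_S(\sigma)=1-\chi(L_S(\sigma)).
\end{equation}
This formula holds in any locally finite connected complex, with its own metric.

\begin{claim}\label{cl:link}
If $|S|\leq s$, then $L_S(\sigma)$ has at most $|S|$ components, all contractible. In particular $|c_S(\sigma)|\leq s$.
\end{claim}
\begin{proof}
Fix $x\in S$, take levels with respect to $x$, and let $r=d(x,\sigma)$. If some vertex of $\sigma$ has level $r+1$, then all vertices of $L_{\{x\}}(\sigma)$ are parents of it, so they span a possibly empty simplex. If $\sigma=\{x\}$, then $L_{\{x\}}(\sigma)$ is empty.

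Otherwise $\sigma$ lies in level $r\geq1$, and its common parents form a non-empty simplex $\tau\subset L_{\{x\}}(\sigma)$. Any other vertex $v$ of $L_{\{x\}}(\sigma)$ has level $r$. It is adjacent to a vertex of $\tau$, because $\sigma\cup\{v\}$ has a common parent.

In all cases $L_{\{x\}}(\sigma)$ is empty or connected of diameter at most $3$. Hence $L_S(\sigma)$ has at most $|S|$ components, each of diameter less than $4s$. Being $k$-large, they are contractible.
\end{proof}

\begin{claim}\label{cl:count}
Let $|S|\leq s$, $x\in S$ and $r\geq0$. At most $4s^3$ simplices satisfy $d(x,\sigma)=r$ and $c_S(\sigma)\neq0$, and none does if $r$ exceeds the diameter of $S$.
\end{claim}
\begin{proof}
Let $\sigma_1,\dots,\sigma_\ell$ be distinct simplices with these properties, where $1\leq\ell\leq4s^3+1$. We must show that $\ell\leq4s^3$ and $r\leq\operatorname{diam}S$.

\emph{Reduction to a chordal complex.} By \eqref{euler} and Claim \ref{cl:link}, each $L_S(\sigma_i)$ is empty or disconnected. In the latter case choose two \emph{witness} vertices in different components. Join every point of $S$ by a geodesic to $x$, to every vertex of every $\sigma_i$, and to every witness. Let $U$ be the full subcomplex on the union of these geodesics. There are at most $7s^5$ of them, so $U$ has width at most $56s^5$. It is connected, and it is chordal by Claim \ref{cl:width}.

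From now on $d$, $P$, $A_S$, $\mu$, $L_S$ and $c_S$ are computed in $U$. Distances can only have increased, and those between the ends of the chosen geodesics are unchanged. Thus we still have $d(x,\sigma_i)=r$ and $A_S(\sigma_i)=\sigma_i$. The new complex $L_S(\sigma_i)$ is contained in the old one and contains the witnesses, so it is empty or disconnected. Its components are chordal, hence contractible. By \eqref{euler}, $c_S(\sigma_i)\neq0$ in $U$.

\emph{Restriction to a subtree.} Let $T$ be a clique tree of $U$. For every simplex $\tau$,
$$\mu(\tau)=\#\{\text{nodes equal to }\tau\}-\#\{\text{edges equal to }\tau\}.$$
Indeed, for each simplex $\tau_0$, both sides have sum $1$ over all $\tau\supset\tau_0$; for the right side, this is because the nodes containing $\tau_0$ form a subtree. Hence, writing $\delta_\sigma$ for the indicator function of $\{\sigma\}$,
\begin{equation}\label{tree}
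c_S=\sum_{\text{nodes }\beta}\delta_{A_S(\beta)}-\sum_{\text{edges }\gamma}\delta_{A_S(\gamma)}.
\end{equation}
For each $y\in S$ choose a node $\beta_y$ containing $y$. If $\gamma$ is the edge at a node $\beta$ that points towards $\beta_y$, then every path from $y$ to $\beta$ meets $\gamma$, so $P_\beta(y)=P_\gamma(y)$.

Let $T_S$ be the union of the paths from $\beta_x$ to the nodes $\beta_z$, $z\in S$. In \eqref{tree}, each node outside $T_S$ cancels against its edge pointing towards $T_S$. Consequently each $\sigma_i$ equals $A_S(\tau)$ for a node or edge $\tau$ of $T_S$, and then $d(x,\tau)=r$.

\emph{Counting along a path.} Let $\tau$ run through the nodes and edges of a path leading away from $\beta_y$. Passing from an edge to the next node does not change $P_\tau(y)$. Passing from a node to the next edge, either $d(y,\tau)$ increases, or it stays the same and $P_\tau(y)$ is replaced by a subset.

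Now consider the path from $\beta_x$ to $\beta_z$. Along it $d(x,\tau)$ is non-decreasing and at most $d(x,z)$, which proves $r\leq\operatorname{diam}S$. The terms with $d(x,\tau)=r$ form an interval. On this interval the non-empty sets $P_\tau(x)$ decrease, so all its terms contain a common vertex. Therefore, for each $y\in S$, the distance $d(y,\tau)$ takes at most two values on it.

The interval consists of at most two parts, each leading away from $\beta_y$. On each part $P_\tau(y)$ changes at most $2s-1$ times. So $A_S(\tau)$ changes at most $s(4s-2)$ times and takes at most $4s^2$ values. There are at most $s$ choices of $z$, whence $\ell\leq4s^3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:straight}]
The sum is finite by Claim \ref{cl:count}. If $S\subset S'$, then $A_S\circ A_{S'}=A_S$, and so
$$c_S(\sigma)=\sum_{\tau:\,A_S(\tau)=\sigma}c_{S'}(\tau).$$
Together with \eqref{compatible}, this shows that $S$ may be enlarged. If $S=\{x\}$ and $A_S(\sigma)=\sigma$, the proof of Claim \ref{cl:link} shows that $L_S(\sigma)$ is non-empty and contractible unless $\sigma=\{x\}$, in which case it is empty. Hence $\str(x)=[x]$.

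For $x,y,z\in S$, let $\varepsilon_\sigma(x,y,z)$ be the smallest of the three $\ell^1$-distances between $\pi_\sigma x$, $\pi_\sigma y$ and $\pi_\sigma z$. Let $g$ be the largest of $(x|y)_\sigma$, $(x|z)_\sigma$ and $(y|z)_\sigma$. With $h=\frac12(d(x,y)+d(x,z)-d(y,z))$, we have
$$d(x,\sigma)-h=(x|y)_\sigma+(x|z)_\sigma-(y|z)_\sigma,$$
and thus $|d(x,\sigma)-h|\leq2g+3/2$. Claims \ref{cl:decay}, \ref{cl:link} and \ref{cl:count} now give
$$\sum_\sigma|c_S(\sigma)|\,\varepsilon_\sigma(x,y,z)\leq s\cdot4s^3\sum_{r\geq0}2q^{|r-h|/2-2}\leq128s^5,$$
where we used $q^{-2}\leq4$ and $2/(1-\sqrt q)\leq4s$.

Finally, choose two of the points $\pi_\sigma x_i$ at maximal distance and move every other point to the nearer of the two. This shows that $\theta(\pi_\sigma x_0,\dots,\pi_\sigma x_j)$ is at most the sum of $\varepsilon_\sigma$ over all triples of indices. We conclude because $128s^5\binom s3\leq B$.
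\end{proof}

Since $S$ may be enlarged, $\str$ commutes with the boundary. It is also $\pi_1(Y)$-equivariant. Choose an equivariant map of sets $Z\to V$, and apply it to the vertices of singular simplices before applying $\str$. This defines an equivariant chain map on the singular chains of $Z$ in degrees less than $s$, compatible with the augmentation. The chain modules are free and $Z$ is contractible, so this map is equivariantly chain homotopic to the identity in these degrees. Thus \emph{every singular cycle of $Y$ of degree less than $s$ is homologous to its straightening.}

If $Y'$ is a second such complex, the same holds on $Y\times Y'$ for
\begin{equation}\label{product}
\str\bigl((x_i,x_i')_i\bigr)=\sum_{\sigma,\sigma'}c_S(\sigma)\,c_{S'}(\sigma')\,\bigl[(\pi_\sigma x_i,\pi_{\sigma'}x_i')_i\bigr],
\end{equation}
where $S=\{x_i\}$ and $S'=\{x'_i\}$.

\begin{proposition}\label{prop:norm}
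Let $2\leq m<s$ and let $a$ be a simplicial $m$-cocycle on $Y$. Then $|\langle a,\zeta\rangle|\leq B\,\|a\|_\infty\|\zeta\|_1$ for every $\zeta\in H_m(Y)$.
\end{proposition}
\begin{proof}
Extend $a$ to affine simplices by requiring it to be affine in each vertex. The extension is an alternating cocycle with the same class and the same sup norm. As $m+1\geq3$, it vanishes on tuples with at most two distinct entries. By \eqref{lipschitz} and Proposition \ref{prop:straight}, its value on each straightened simplex is at most $B\|a\|_\infty$ in absolute value.
\end{proof}

\section{Proof of Theorem \ref{thm:large}}\label{sec:large}
In this section and in Section \ref{sec:small} we take $s=p+1$. Since $p\geq8$,
\begin{equation}\label{B}
B^2=484(p+1)^{16}\leq p^{20}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Apply Proposition \ref{prop:cover} with $Q=1$, $D=m$ and $k=200s^5$. We obtain a complex $Y$ of dimension $m$ and a class $\alpha\in H_m(Y,\Q)$, which has non-zero norm by \eqref{alpha} and Proposition \ref{prop:norm}. Let $z$ be the simplicial cycle representing $\alpha$, and let $|z|$ be the sum of the absolute values of its coefficients, so that $\|\alpha\|_1\leq|z|$. Define $Y',\alpha',z'$ likewise in dimension $n$. Orient the top simplices so that all coefficients of $z$ and $z'$ are non-negative.

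For an affine $p$-simplex in a top cell $\sigma\times\sigma'$ of $Y\times Y'$, let $\vol$ be its signed volume, normalised so that the cell has volume $1$. Set $\vol=0$ in the other cells. This is a cocycle on affine chains, and
$$\langle\vol,\alpha\times\alpha'\rangle=|z|\,|z'|.$$

The incidence matrix of a bipartite graph is totally unimodular. Therefore every non-degenerate $p$-simplex spanned by vertices of $\sigma\times\sigma'$ has volume $\pm\binom pm^{-1}$. The function $\vol[(a_i,a_i')_i]$ is affine in each $a_i$ and in each $a'_i$, so it is bounded by $\binom pm^{-1}$. It vanishes whenever the tuple $(a_i)$ or the tuple $(a_i')$ has at most two distinct entries, because $m,n\geq2$. Applying \eqref{lipschitz} to each of the two tuples in turn, we get
$$\bigl|\vol[(a_i,a_i')_i]\bigr|\leq\binom pm^{-1}\theta\bigl((a_i)\bigr)\,\theta\bigl((a'_i)\bigr).$$

By \eqref{product} and Proposition \ref{prop:straight}, $\vol$ is at most $B^2\binom pm^{-1}$ in absolute value on each straightened simplex. Evaluating it on the straightening of an arbitrary cycle representing $\alpha\times\alpha'$ yields
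$$\|\alpha\times\alpha'\|_1\geq B^{-2}\binom pm|z|\,|z'|\geq p^{-20}\binom pm\|\alpha\|_1\|\alpha'\|_1.$$
Proposition \ref{prop:realise} finishes the proof.
\end{proof}

\section{Proof of Proposition \ref{prop:cup}}\label{sec:cup}
As in \cite{BC}, we use that alternation preserves cohomology classes and does not increase norms.

\begin{proof}[Proof of Proposition \ref{prop:cup}]
Let $a,b$ be bounded alternating singular cocycles of degrees $m,n$ on a space, and fix a singular $p$-simplex. Restricting to its faces, we view $a$ and $b$ as elements of $\Lambda^{m+1}\R^{p+1}$ and $\Lambda^{n+1}\R^{p+1}$. Their Euclidean norms satisfy
$$|a|^2\leq\binom{p+1}{m+1}\|a\|_\infty^2,\qquad|b|^2\leq\binom{p+1}{n+1}\|b\|_\infty^2.$$
The value of $\Alt(a\cup b)$ on our simplex is
$$\frac1{(p+1)!}\sum_{\tau\in\operatorname{Sym}(p+1)}\operatorname{sign}(\tau)\,a(\tau_0,\dots,\tau_m)\,b(\tau_m,\dots,\tau_p).$$
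Group the permutations according to the set $I=\{\tau_0,\dots,\tau_m\}$ and the vertex $\tau_m\in I$. The $m!\,n!$ terms in each group are equal. With $u=(1,\dots,1)$, the value is therefore
$$\frac{m!\,n!}{(p+1)!}\sum_{|I|=m+1}\pm\,a(I)\,(\iota_ub)(I^c),$$
where $\iota_u$ denotes contraction. Since $|\iota_ub|\leq\sqrt{p+1}\,|b|$, the Cauchy--Schwarz inequality gives
$$\|\Alt(a\cup b)\|_\infty\leq\sqrt{\frac{p+1}{(m+1)(n+1)}}\;\|a\|_\infty\|b\|_\infty.$$
Apply this on $M\times N$ to the pull-backs of cocycles dual to $[M]$ and $[N]$, and conclude by duality.
\end{proof}

\section{Proof of Theorem \ref{thm:small}}\label{sec:small}
The estimate of Section \ref{sec:cup} is nearly sharp when $a$ and $b$ come from Hodge dual forms whose values are evenly spread. We produce a cycle made of such simplices and transfer it to the coverings.

\begin{claim}\label{cl:form}
There is a constant $m$-form $\varphi$ on $\R^p$ with coefficients $\pm1$ such that
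$$\kappa:=\sup_{|w_i|\leq1}|\varphi(w_1,\dots,w_m)|$$
satisfies $\kappa^2\leq8p^3$.
\end{claim}
\begin{proof}
Choose the coefficients independently and uniformly. The $m\times m$ minors of $m$ unit vectors have sum of squares at most $1$. By Hoeffding's inequality, the value of $\varphi$ on these vectors exceeds $\sqrt{2p^3}$ in absolute value with probability at most $2e^{-p^3}$.

The unit sphere has a $\frac1{2m}$-net with at most $(4m+1)^p\leq e^{mp}$ points. As $2e^{m^2p-p^3}<1$, some $\varphi$ is bounded by $\sqrt{2p^3}$ on all $m$-tuples from the net. By multilinearity, $\kappa\leq\sqrt{2p^3}+\kappa/2$.
\end{proof}

The Hodge dual $*\varphi$ has the same constant $\kappa$, and $\varphi\wedge*\varphi=\binom pm\,dx_1\wedge\dots\wedge dx_p$.

\begin{proof}[Proof of Theorem \ref{thm:small}]
\emph{A cycle in the torus.} We use a discrete form of Thurston's smearing \cite{thurston}. Let $(u_0,\dots,u_p)$ be a positively oriented regular simplex in $\R^p$ with edges of length $\sqrt2R$. Its $j$-faces have volume $\sqrt{j+1}\,R^j/j!$. For $g$ in the compact space $\Z^p\backslash\operatorname{Isom}(\R^p)$, let $\Delta_g$ be the image in $\R^p/\Z^p$ of the affine simplex
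$$\bigl[\lfloor gu_0\rfloor,\dots,\lfloor gu_p\rfloor\bigr],$$
where each coordinate is rounded down. Only finitely many singular simplices arise in this way. Using the right-invariant probability measure, set
$$z=\int\det(g)\,\Delta_g\,dg.$$
Right multiplication by the reflection in the $i$-th facet of $(u_0,\dots,u_p)$ preserves the measure and the $i$-th face of $\Delta_g$, and changes the sign of $\det(g)$. So $z$ is a cycle, and its norm is at most $1$.

The cocycles $b=m!\int\varphi$ and $b'=n!\int*\varphi$ are alternating and take integer values on the faces of the $\Delta_g$. As $R\to\infty$, these values are bounded by integers
$$Q=(1+o(1))\,\kappa\sqrt{m+1}\,R^m,\qquad Q'=(1+o(1))\,\kappa\sqrt{n+1}\,R^n.$$
By de Rham's theorem,
$$\lambda:=\langle b\cup b',z\rangle=m!\,n!\int_z\varphi\wedge*\varphi=(1+o(1))\sqrt{p+1}\,R^p.$$
Since $(m+1)(n+1)\leq p(p+1)$, we can fix $R$ so large that
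\begin{equation}\label{QQ}
QQ'\leq8p^4\lambda.
\end{equation}

\emph{Transfer to the coverings.} Apply Proposition \ref{prop:cover}, with $D=p$ and $k=200s^5$, to the parameters $(m,Q)$ and to the parameters $(n,Q')$. Denote the resulting objects by $K,\eta,Y,t,\alpha$ and $K',\eta',Y',t',\alpha'$. By \eqref{alpha} and Proposition \ref{prop:norm},
\begin{equation}\label{lower}
\|\alpha\|_1\geq\frac1{BQ},\qquad\|\alpha'\|_1\geq\frac1{BQ'}.
\end{equation}

Let $\Delta$ be a face of some $\Delta_g$. The cocycles $b,b'$ restrict on $\Delta$ to simplices $\omega,\omega'$ of $K,K'$. Choose ordered simplices $(v_i)$ and $(v_i')$ independently, with laws $t(\omega)$ and $t'(\omega')$. Assign to $\Delta$ the expectation of the affine simplex $[(v_i,v_i')_i]$ in $Y\times Y'$. This assignment commutes with the face maps and does not increase norms. It sends $z$ to a cycle, whose class $\zeta\in H_p(Y\times Y')$ satisfies $\|\zeta\|_1\leq1$.

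The Alexander--Whitney map involves only faces. Hence it sends this cycle to $(t\otimes t')(y)$, where $y$ is the $p$-cycle of $K_{\leq p}\otimes K'_{\leq p}$ obtained from $z$ by recording $b$ on the front faces and $b'$ on the back faces. By \eqref{homology} and the K\"unneth formula, the class of $y$ has components only in bidegrees $(p,0)$, $(m,n)$ and $(0,p)$. Evaluating the tautological cocycles shows that the middle component is $\lambda\,\eta\otimes\eta'$. Thus, for some classes $\xi\in H_p(Y)$ and $\xi'\in H_p(Y')$,
$$\zeta=\xi\times[\mathrm{pt}]\pm\lambda\,\alpha\times\alpha'+[\mathrm{pt}]\times\xi'.$$
The first and last terms are the images of $\zeta$ under the projections to the two factors, so each has norm at most $1$. It follows that $\|\alpha\times\alpha'\|_1\leq3/\lambda$. Combining this with \eqref{B}, \eqref{QQ} and \eqref{lower}, we obtain
$$\frac{\|\alpha\times\alpha'\|_1}{\|\alpha\|_1\|\alpha'\|_1}\leq\frac{3B^2QQ'}{\lambda}\leq24\,p^{24}\leq p^{26}.$$
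We conclude by Proposition \ref{prop:realise}.
\end{proof}

\begin{remark}
Intermediate ratios occur as well. Take the wedge of the two complexes $Y$ used in Sections \ref{sec:large} and \ref{sec:small}, join the two classes $\alpha$ by a segment, and do the same for the second factor. Retracting onto the wedge summands shows that the norms do not vanish along these segments, and that the ratios at the two ends are unchanged. The ratio varies continuously, and Proposition \ref{prop:realise} applies at rational parameters. So the values of $\varrho$ in dimensions $m,n\geq4$ are dense in the interval $\bigl[p^{26},\,p^{-20}\binom pm\bigr]$ whenever it has positive length.
\end{remark}

\end{document}
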